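\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Pb{\mathbb P}
\def\Eb{\mathbb E}
\def\Gr{\mathsf G}
\def\Ev{\mathcal E}
\def\ve{\varepsilon}
\def\ka{\kappa}

\subjclass[2020]{Primary 20F65, 20F67; Secondary 60B15, 60J50}

\title[Entropy, drift and growth]{Entropy, drift and growth in relatively hyperbolic groups and groups with contracting elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The entropy $h$ and the drift $l$ of a random walk on a group are related to the growth rate $v$ by the inequality $h\le lv$. We study the case of equality for groups acting properly with a contracting element. The step distribution $\mu$ is admissible, possibly non-symmetric, and satisfies $\sum|g|e^{v|g|}\mu(g)<\infty$.

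The first part shows that equality holds exactly when the Green metric differs from $v$ times the orbit metric by a bounded function. No Ancona inequality is assumed.

The second part treats cocompact actions on graphs. Using tubes of translates of a contracting axis, we show that equality forces the group to be virtually free. In particular $h<lv$ for every word metric on a non-elementary relatively hyperbolic group which is not virtually free, whatever its parabolic subgroups are. This settles a problem left open by Dussaule and Gekhtman. For hyperbolic groups it weakens the moment assumption in a theorem of Gou\"ezel, Math\'eus and Maucourant.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Part I.} Let a group $G$ act by isometries on a geodesic metric space $X$ with a basepoint $o$. For $x,y\in G$ put $d(x,y)=d_X(xo,yo)$ and $|x|=d(e,x)$. The action is {\it proper} if the balls $B(x,R)=\{y\in G: d(x,y)\le R\}$ are finite. A probability measure $\mu$ on $G$ is {\it admissible} if its support generates $G$ as a semigroup. Let $Z_n$ be the product of $n$ independent elements with law $\mu$. The {\it entropy}, the {\it drift} and the {\it growth rate} are
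$$h=\lim\frac{-\Eb\log\mu^{*n}(Z_n)}{n},\qquad l=\lim\frac{\Eb|Z_n|}{n},\qquad v=\limsup\frac{\log\#B(e,n)}{n}.$$

Guivarc'h \cite{Gu} proved that $h\le lv$. Equality means that the walk spreads over as many elements as its speed allows, on the exponential scale. It holds for the simple random walk on a free group. Vershik \cite{V} raised the problem of deciding for which groups, word metrics and measures it holds. We consider this problem for the following class of actions.

\begin{dfn}\label{contr}
An element $a\in G$ is {\it contracting} if $n\mapsto a^no$ is a quasi-isometric embedding of $\Z$, and if there is $C>0$ such that the nearest point projection to $\langle a\rangle o$ of every geodesic lying at distance at least $C$ from $\langle a\rangle o$ has diameter at most $C$.
\end{dfn}

Such elements are often called strongly contracting. On the measure we impose the condition
$$\sum_{g\in G}|g|\,e^{v|g|}\mu(g)<\infty.\eqno(\mathrm M)$$
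It holds if $\mu$ is finitely supported. It also holds if $\mu$ has a {\it superexponential moment}, that is, if $\sum c^{|g|}\mu(g)<\infty$ for all $c>1$.

Let $F(x,y)$ be the probability that the walk started at $x$ ever visits $y$. The function $-\log F$ is the {\it Green metric}. Our first result describes the case of equality in terms of it.

\medskip
\noindent{\bf Theorem A.} {\it Let $G$ be a group which is not virtually cyclic and acts properly on a geodesic space, with a contracting element and with $v<\infty$. Let $\mu$ be admissible and satisfy {\rm(M)}. Then $h=lv$ if and only if there is a constant $C$ such that}
$$C^{-1}e^{-v|g|}\le F(e,g)\le Ce^{-v|g|}\qquad(g\in G).$$

\medskip
\noindent{\bf Corollary} (Corollary \ref{cat}). {\it Let $G$ act properly and cocompactly on a proper {\rm CAT(0)} space, with a rank one isometry. If $G$ is not hyperbolic then $h<lv$ for every admissible measure satisfying {\rm(M)}.}

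\bigskip
\noindent{\bf Part II.} If $X$ is a graph and $o$ is a vertex, then $d$ takes integer values. This leads to the main result of the paper.

\medskip
\noindent{\bf Theorem B.} {\it Let $G$ act properly and cocompactly on a connected locally finite graph, with a contracting element. If $h=lv$ for some admissible measure satisfying {\rm(M)}, then $G$ is virtually free.}

\medskip
\noindent{\bf Corollary} (Corollary \ref{relhyp}). {\it Let $G$ be a finitely generated group which is non-elementary relatively hyperbolic or, more generally, has non-trivial Floyd boundary. If $G$ is not virtually free, then $h<lv$ for every word metric and every admissible measure satisfying {\rm(M)}.}

\medskip
Theorem B also applies to groups which are not relatively hyperbolic. One example is a non-free right-angled Artin group which is not a direct product, with its standard generators. The locally free groups of \cite{VNB} on at least three generators are of this kind.

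\medskip
\noindent{\bf Historical remarks and comments.} We group the earlier results by the class of groups to which they apply.

\smallskip
\noindent{\it Case 1. $G$ is hyperbolic.} For finitely supported symmetric measures and cocompact actions, Theorem A is due to Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM2}. Gou\"ezel, Math\'eus and Maucourant proved Theorem B for word metrics and measures with a superexponential moment \cite[Theorem 1.5]{GMM}. The idea of using the rationality of stable lengths against the equality is theirs. They also treat non-admissible measures, which we do not.

\smallskip
\noindent{\it Case 2. $G$ is relatively hyperbolic.} Dussaule and Gekhtman \cite{DG} proved Theorem A for word metrics and superexponential moments, using the Ancona inequalities of \cite{GGPY}. Their main applications give $h<lv$ in three situations:
\begin{itemize}
\item some parabolic subgroup is virtually abelian of rank at least $2$, and $\mu$ is finitely supported;
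\item $G$ is a free product with an adapted word metric, and one factor is nilpotent and not virtually cyclic;
\item the Bowditch boundary is a sphere of dimension at least $2$, or satisfies a weaker connectedness condition.
\end{itemize}
They leave open whether $h=lv$ always implies that $G$ is virtually free, and note that this would follow from an unproved statement on midpoints of geodesics \cite[\S1.5]{DG}. Corollary \ref{relhyp} proves the implication by another route.

\smallskip
\noindent{\it Case 3. $G$ has a contracting element.} Here Ancona inequalities have been obtained along special families of geodesics \cite{CDG,LY}. We do not use them. We first deduce an upper bound for $F$ from the equality $h=lv$, and then obtain the Ancona type estimates from this bound by summing a convergent series. This is why the single moment (M) is enough.

\smallskip
Our proof needs contraction in the space where $l$ and $v$ are measured, so it does not answer the following.

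\smallskip
\noindent{\bf Question.} Let $G$ be a finitely generated acylindrically hyperbolic group, and let $h=lv$ for a word metric and a finitely supported admissible measure. Must $G$ be virtually free?

\medskip
One geometric step (Lemma \ref{tube}) has an analogue in the paper of Gerasimov and Potyagailo \cite[\S\S3, 5, 6]{GP1}. They consider {\it tubes}, sequences in which each term lies between its two neighbors. Betweenness propagates along a tube, so every quasigeodesic joining its ends passes close to all its terms. Nothing needs to be known about the horospheres lying between consecutive terms. Our tubes consist of translates of a contracting axis, as in Yang's admissible paths \cite{Y1}, and we show that random paths follow a tube just as geodesics do.

In Section 5 an almost arbitrary group element plays a role similar to that of the horosphere. It follows that a boundary version of the Green function takes values in a discrete subgroup of $\mathbb R_{>0}$. The main new step is Proposition \ref{cross}: by a maximum principle, the cross-ratios of this function at two distant pairs are exactly $1$. In Section 7 we conclude that the graph is quasi-isometric to a tree.

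\section{Random walks on groups}

\noindent{\bf Convention.} {\it Unless stated otherwise, $G$, $X$ and $\mu$ satisfy the assumptions of Theorem A, and $a$ is a fixed contracting element.}

\medskip
The group $G$ contains a free subgroup of rank two \cite{S,Y2}. So $v>0$ and the walk is transient. The Green function is
$$\Gr(x,y)=\sum_{n\ge0}\mu^{*n}(x^{-1}y)=F(x,y)\Gr(e,e).$$
We have $F>0$ and $F(x,y)\ge F(x,z)F(z,y)$. A function $u$ is {\it harmonic} if $u(x)=\sum_s\mu(s)u(xs)$ for all $x$. The function $F(\cdot,y)$ satisfies this identity at every $x\ne y$. A non-negative harmonic function satisfies
\begin{equation}\label{harn}
u(x)\ge F(x,y)u(y).
\end{equation}
The reflected measure $\check\mu(g)=\mu(g^{-1})$ is also admissible and satisfies (M). Its hitting probabilities are $\check F(x,y)=F(y,x)$.

The {\it bridge} from $x$ to $y$ is the random finite sequence which equals $(x=z_0,\dots,z_k=y)$ with probability $\prod_i\mu(z_{i-1}^{-1}z_i)/\Gr(x,y)$. For a finite set $B$, let $F_B(x,z)$ be the probability that $z$ is the first point of $B$ visited by the walk started at $x$. Then
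\begin{equation}\label{entry}
\Pb(\text{the bridge from $x$ to $y$ meets }B)=\sum_{z\in B}\frac{F_B(x,z)F(z,y)}{F(x,y)}.
\end{equation}
In particular the bridge visits $z$ with probability $F(x,z)F(z,y)/F(x,y)$.

Put
$$D(g)=-\log F(e,g)-v|g|,\qquad (x|y)=\tfrac12\bigl(|x|+|y|-d(x,y)\bigr).$$
Then
\begin{equation}\label{subadd}
D(xy)\le D(x)+D(y)+2v\,(x^{-1}|y).
\end{equation}
Since $v<\infty$ and $\Eb|Z_1|<\infty$, the measure $\mu$ has finite Shannon entropy. Hence $\log F(e,Z_1)$ is integrable. For a transient walk of finite entropy on a countable group, $-\frac1n\log F(e,Z_n)\to h$ almost surely and in $L^1$ \cite[Theorem 1.1]{BHM1}. Thus
\begin{equation}\label{lln}
D(Z_n)/n\to h-lv\quad\text{almost surely and in }L^1.
\end{equation}
Passing from $\mu$ to $\frac12(\mu+\delta_e)$ leaves $F$ unchanged and halves both $h$ and $l$. So we assume that $\mu(e)>0$.

\medskip
\noindent{\bf Notation.} The letters $C,c$ denote positive constants which may change from line to line. We write $f\asymp f'$ if $c\le f/f'\le C$. A subscript, as in $C_T$ or $\asymp_T$, shows dependence on a parameter. The letters $T,T'$ denote non-negative integers.

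\section{Contracting elements and tubes.}

\subsection{Projection to the axis.}
Put $A=\langle a\rangle o$. For $x\in G$ let $\tau(x)$ be the least $k$ such that $a^ko$ is a point of $A$ nearest to $xo$. Then $\tau(e)=0$ and $\tau(a^kx)=\tau(x)+k$. The following facts are standard.

\begin{lem}\label{proj}
There is an integer $\ka\ge1$ such that the following hold for all $x,y\in G$.
\begin{itemize}
\item[\sf1)] $|\tau(x)-\tau(y)|\le\ka\,d(x,y)+\ka$.
\item[\sf2)] If $\tau(x)\le k\le\tau(y)$ and $\tau(y)-\tau(x)\ge\ka$, then every geodesic between $xo$ and $yo$ passes within $\ka/2$ of $a^ko$.
\end{itemize}
Furthermore:
\begin{itemize}
\item[\sf3)] For every $N$ there are $t_1=e,t_2,\dots,t_N\in G$ and $T$ such that, for each $x\in G$, at most one index $i$ satisfies $|\tau(t_i^{-1}x)|>T$.
\end{itemize}
\end{lem}

\begin{proof}
Define $\tau$ on $X$ in the same way, and let $C$ be as in Definition \ref{contr}. The function $\tau$ has bounded oscillation on each geodesic segment outside the open $C$-neighborhood of $A$. It also has bounded oscillation on each set of diameter $1$ in the closed $C$-neighborhood. So if $\tau(y)-\tau(x)$ is large, a geodesic from $xo$ to $yo$ contains a finite sequence of points, all within $C$ of $A$, along which $\tau$ moves by bounded jumps from about $\tau(x)$ to about $\tau(y)$. This gives 2). Taking $k=\tau(x)$ and $k=\tau(y)$ in 2) we get $|a^{\tau(y)-\tau(x)}|\le d(x,y)+\ka$. Hence 1) holds after increasing $\ka$.

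The element $a$ lies in a virtually cyclic subgroup $E(a)$ such that, for $t\notin E(a)$, any bounded neighborhoods of $A$ and $tA$ have bounded intersection \cite[\S2]{Y2}, \cite{S}. Take the $t_i$ in distinct left cosets of $E(a)$. Suppose that $|\tau(t_i^{-1}x)|$ and $|\tau(t_j^{-1}x)|$ are both large. By 2), a geodesic from $o$ to $xo$ contains points far from $o$ which are at a bounded distance from both $t_iA$ and $t_jA$. So $i=j$, which gives 3).
\end{proof}

Apply 3) with $N=2$, put $b=t_2$, and increase $\ka$ so that
\begin{equation}\label{two}
\min\bigl(|\tau(x)|,|\tau(b^{-1}x)|\bigr)\le\ka\qquad(x\in G).
\end{equation}
Under the assumptions of \ref{proj}.2 we have
\begin{equation}\label{add}
d(x,y)\ \ge\ d(x,a^k)+d(a^k,y)-\ka\ \ge\ |x|+|y|-2|a^k|-\ka.
\end{equation}
Consequently, for all $n\ge0$,
\begin{equation}\label{tail}
\begin{aligned}
\tau(x)\le T&\ \Longrightarrow\ d(x,a^n)\ge|x|+|a^n|-C_T,\\
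\tau(x)\ge-T&\ \Longrightarrow\ d(a^{-n},x)\ge|x|+|a^n|-C_T.
\end{aligned}
\end{equation}
Indeed, for $n\ge T+\ka$ this is \eqref{add}, and for smaller $n$ it is the triangle inequality.

The next lemma is a form of Yang's extension lemma and growth estimate \cite{Y2}.

\begin{lem}\label{ext}
{\sf1)} For every $N$ there are elements $s_{ij}$ $(1\le i,j\le N)$ with the following property. Given $x,y\in G$, for at least $(N-1)^2$ pairs $(i,j)$ every geodesic from $o$ to $xs_{ij}yo$ passes within $C_N$ of $xo$, and $|xs_{ij}y|\ge|x|+|y|-C_N$.

{\sf2)} $\#\{x: n\le|x|<n+1\}\le Ce^{vn}$ for all $n\ge0$.
\end{lem}

\begin{proof}
1) Take $t_i$ and $T$ from \ref{proj}.3 and put $s_{ij}=t_ia^{2T+\ka}t_j^{-1}$. For all but at most one $i$ and all but at most one $j$ we have $\tau(t_i^{-1}x^{-1})\le T$ and $\tau(a^{2T+\ka}t_j^{-1}y)\ge T+\ka$. Apply \ref{proj}.2 to these two elements and translate by $xt_i$.

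2) Denote the set by $S_n$ and take $N=2$. Send $(x,y)\in S_n\times B(e,m)$ to a product $xs_{ij}y\in B(e,n+m+C)$ given by 1). The point $xo$ is boundedly close to a fixed geodesic from $o$ to $xs_{ij}yo$, and its distance from $o$ is known up to $1$. By properness the map has bounded multiplicity, so $\#S_n\cdot\#B(e,m)\le C\,\#B(e,n+m+C)$. By iteration $(\#S_n/C)^k\le\#B(e,k(n+C))$. Now take $k$-th roots and let $k\to\infty$.
\end{proof}

\subsection{Betweenness relation, tubes, reduced elements.}
We use the notation and terminology of \cite[\S3.1]{GP1}.

\begin{dfn}
We write $x-g-y\ (k)$, and say that $g$ is {\it $k$-between} $x$ and $y$, if $\tau(g^{-1}x)\le-k$ and $\tau(g^{-1}y)\ge k$. A sequence $(g_i)_{i\in\Z}$ is a {\it $k$-tube} if $g_{i-1}-g_i-g_{i+1}\ (k)$ for all $i$.
\end{dfn}

\begin{lem}\label{tube}
For every $k\ge\ka$ there is $k'\ge k$ such that every $k'$-tube satisfies $g_i-g_j-g_m\ (k)$ for all $i<j<m$.
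\end{lem}

\begin{proof}
Choose $k'\ge k+\ka$ such that $|a^p|>|a^k|+3\ka$ for all $p\ge k'$. We prove that $\tau(g_j^{-1}g_m)\ge k$ by induction on $m-j$. The other inequality is symmetric.

The case $m=j+1$ is clear. Otherwise translate so that $g_j=e$, and put $z=g_{j+1}$, $y=g_m$ and $p=\tau(z)\ge k'$. By induction $e-z-y\ (k)$, so \eqref{add} gives $|z|+d(z,y)\le|y|+\ka$. It also gives $|a^p|+d(a^p,z)\le|z|+\ka$. Therefore
$$|a^p|+d(a^p,y)\le|y|+2\ka.$$
If $\tau(y)<k$, then \eqref{add} applied to $y$ and $a^p$ gives $d(a^p,y)\ge|y|-|a^k|-\ka$. Thus $|a^p|\le|a^k|+3\ka$, contrary to the choice of $k'$.
\end{proof}

\begin{dfn}
An element $g$ is {\it $T$-reduced} if $\tau(ga^n)\ge-T$ and $\tau(g^{-1}a^{-n})\le T$ for all $n\ge0$. It is {\it reduced} if it is $T$-reduced for some $T$.
\end{dfn}

The identity is reduced. If $g$ is $T$-reduced, then the powers of $a^nga^n$ form an $(n-T)$-tube. Also, by \eqref{tail},
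\begin{equation}\label{redadd}
|a^nga^n|\ge2|a^n|+|g|-C_T.
\end{equation}

\begin{lem}\label{red}
{\sf1)} Suppose that $\tau(g)\ge-T$, $\tau(g^{-1})\le T'$, and $|g|$ is large enough in terms of $T,T'$. Then $\tau(ga^n)\ge-T-\ka$ and $\tau(g^{-1}a^{-n})\le T'+\ka$ for all $n\ge0$.

{\sf2)} There is $T_0$ such that, for all but finitely many $g$, one of the elements $b^{-i}gb^j$ with $i,j\in\{0,1\}$ is $T_0$-reduced.
\end{lem}

\begin{proof}
1) Here $C$ depends on $T,T'$. By \eqref{tail}, $|ga^n|\ge|g|+|a^n|-C$. If $\tau(ga^n)<-T-\ka$, then \eqref{add} with $k=-T$ gives
$$|a^n|=d(ga^n,g)\ge|ga^n|+|g|-C\ge|a^n|+2|g|-2C.$$
This fails for large $|g|$. The second inequality is symmetric.

2) By \eqref{two}, choose $i$ with $|\tau(b^{-i}g)|\le\ka$, and then $j$ with $|\tau(b^{-j}g^{-1}b^i)|\le\ka$. By \ref{proj}.1 we have $|\tau(b^{-i}gb^j)|\le2\ka+\ka|b|$. Now apply 1).
\end{proof}

\section{The Green metric in the case of equality.}

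\subsection{Cut times of the random walk.}
Decomposing a power of $\mu$ as in the next proof is a device of Gou\"ezel \cite{Go}. Much sharper estimates of this kind for contracting elements are due to Choi \cite{Ch}.

\begin{lem}\label{tight}
For every $\ve>0$ there is $T$ such that, for all $g\in G$ and $n\ge0$,
$$\Pb\bigl((g|Z_n)>T\bigr)\le\ve\qquad\text{and}\qquad\Pb\bigl(|\tau(gZ_n)-\tau(g)|>T\bigr)\le\ve.$$
The same holds for the $\check\mu$-walk.
\end{lem}

\begin{proof}
Take $N>4/\ve$. Let $\eta$ be the law of $s_{ij}$ for a uniformly chosen pair $(i,j)$. As $\mu$ is admissible and $\mu(e)>0$, we have $\mu^{*m}\ge c\,\eta$ for some $m$ and $c>0$. Cut the increments into blocks of length $m$. We can mark the blocks independently, each with probability $c$, so that the product of a marked block has law $\eta$. Let $\sigma$ be the number of the first marked block.

If $n<\sigma m$ we use $(g|Z_n)\le|Z_n|$. If $n\ge\sigma m$, write $Z_n=UsV$, where $U=Z_{(\sigma-1)m}$ and $s$ is the product of the marked block. Given $\sigma,U,V$, the element $s$ has law $\eta$. By \ref{ext}.1, with probability at least $1-2/N$ we have $d(g,Z_n)\ge d(g,U)+|V|-C_N$, and hence $(g|Z_n)\le|U|+C_N$.

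So $(g|Z_n)\le C_N+\max_{i\le\sigma m}|Z_i|$ outside an event of probability at most $\ve/2$. The right side is almost surely finite and does not depend on $g$ or $n$. The first estimate follows.

Suppose that $|\tau(gZ_n)-\tau(g)|>T\ge\ka$. By \eqref{add}, one of the two elements $x=g^{-1}a^{\tau(g)\pm T}$ satisfies $(x|Z_n)\ge|x|-\ka/2$. By \ref{proj}.1, $|x|\ge T/\ka-1$. Thus the second estimate follows from the first.
\end{proof}

Extend the walk to all $n\in\Z$, so that $Z_0=e$ and the increments $Z_{n-1}^{-1}Z_n$ are independent with law $\mu$.

\begin{lem}\label{cut}
For some $r$ the event $\Ev=\{(Z_m|Z_n)\le r\ \text{for all}\ m\le0\le n\}$ has positive probability.
\end{lem}

\begin{proof}
Take $T$ from Lemma \ref{tight} for $\ve=1/4$. Let $\sigma$ be the first $n\ge0$ with $|\tau(Z_n)|>2T$. By the Markov property at time $\sigma$,
$$\tfrac34\,\Pb(\sigma\le n)\le\Pb(|\tau(Z_n)|>T)\le\tfrac14.$$
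So $\sup_{n\ge0}|\tau(Z_n)|\le2T$ with positive probability. The same is true for negative times.

Fix a word of some length $i$ in the support of $\mu$ which represents $a^{4T+\ka}$. Consider three events: $|\tau(Z_m)|\le2T$ for all $m\le0$; the first $i$ increments spell the word; $|\tau(Z_i^{-1}Z_n)|\le2T$ for all $n\ge i$. They are independent and have positive probability. On their intersection $\tau(Z_n)\ge2T+\ka$ for $n\ge i$, so $(Z_m|Z_n)$ is bounded by \eqref{add}. For $0\le n<i$ it is bounded by $|Z_n|$.
\end{proof}

\subsection{Inserting an element into a typical trajectory.}
By \ref{ext}.2, for every integer $J\ge1$,
\begin{equation}\label{series}
\sum_{n\ge0}\Eb\,e^{D(Z_n)-|Z_n|/J}=\Gr(e,e)\sum_{x\in G}e^{-(v+1/J)|x|}\le CJ.
\end{equation}
The positive part of $D$ satisfies
\begin{equation}\label{plus}
D^+(x)\le e^{D(x)-|x|/J}+|x|/J.
\end{equation}
As $\Eb|Z_n|\le Cn$, we obtain
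\begin{equation}\label{upper}
\sum_{n=0}^J\Eb D^+(Z_n)\le CJ.
\end{equation}
Together with \eqref{lln} this recovers the inequality $h\le lv$.

\begin{lem}\label{typ}
If $h=lv$, there are $M$ and $\beta>0$ such that $\Pb(|D(Z_N)|\le M)\ge\beta$ for infinitely many $N$.
\end{lem}

\begin{proof}
Put $p=\Pb(\Ev)$. Let $\Pb'$ and $\Eb'$ denote probability and expectation conditioned on $\Ev$. Let $0=\nu_0<\nu_1<\cdots$ be the successive return times to $\Ev$ under the shift of the increments. The first return map preserves $\Pb'$. By Kac's formula $\Eb'\nu_j=j/p$ and $\Eb'|Z_{\nu_j}|\le j\,\Eb|Z_1|/p$, and $D(Z_{\nu_j})$ is $\Pb'$-integrable.

By \eqref{subadd} and the definition of $\Ev$,
$$D(Z_{\nu_{kj}})\le\sum_{i=1}^k\Bigl(D\bigl(Z_{\nu_{(i-1)j}}^{-1}Z_{\nu_{ij}}\bigr)+2vr\Bigr).$$
Divide by $k$ and let $k\to\infty$. The left side tends to $0$ by \eqref{lln}. By the ergodic theorem the right side tends to a function with mean $\Eb'D(Z_{\nu_j})+2vr$. Hence $\Eb'D(Z_{\nu_j})\ge-2vr$ for every $j$.

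On the other hand, \eqref{series} and \eqref{plus} give $\sum_{j=1}^J\Eb'D^+(Z_{\nu_j})\le CJ$. Since $|D|=2D^+-D$, there is $M$ such that
$$\sum_{j=1}^J\Eb'|D(Z_{\nu_j})|\le MJ/4\qquad\text{for all }J.$$
By Markov's inequality $\sum_{j\le J}\Pb'(|D(Z_{\nu_j})|>M)\le J/4$ and $\Pb'(\nu_J>4J/p)\le1/4$. Therefore
$$\sum_{1\le n\le4J/p}\Pb(|D(Z_n)|\le M)\ge pJ/2$$
for all $J$. So we can take $\beta=p^2/10$.
\end{proof}

\begin{prop}\label{plant}
If $h=lv$, there is an integer $M$ such that for every $g\in G$ one can find $x,y\in G$ with
\begin{itemize}
\item[\sf1)] $|D(xgy)|\le M$, $D(x)\le M$ and $D(y)\le M$;
\item[\sf2)] $|xgy|\ge|x|+|g|+|y|-M$;
\item[\sf3)] $|\tau(x^{-1})|\le M$, $|\tau(y)|\le M$ and $|\tau(gy)-\tau(g)|\le M$.
\end{itemize}
\end{prop}

\begin{proof}
Write $g=s_1\cdots s_k$ with $k\ge1$ and $\mu(s_i)>0$. Take $N>k$ independent increments, and choose $n$ uniformly in $\{0,\dots,N-k\}$. Replace the increments numbered $n+1,\dots,n+k$ by $s_1,\dots,s_k$. The product of the new sequence is $xgy$, where, given $n$, the elements $x$ and $y$ are independent with laws $\mu^{*n}$ and $\mu^{*(N-k-n)}$.

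The law of the new sequence has density $W_N/\Eb W_N$ with respect to $\mu^{\otimes N}$, where $W_N$ counts the occurrences of the word $s_1\dots s_k$. This density tends to $1$ in $L^1$ by the ergodic theorem. So by Lemma \ref{typ} we can choose $N$, depending on $g$, such that $|D(xgy)|\le M$ with probability at least $\beta/2$.

Consider the seven quantities
$$D(x),\quad D(y),\quad(x^{-1}|gy),\quad(g^{-1}|y),\quad|\tau(x^{-1})|,\quad|\tau(y)|,\quad|\tau(gy)-\tau(g)|.$$
There is $M'$, independent of $g$ and $N$, such that each of them exceeds $M'$ with probability at most $\beta/20$. For the first two this follows from \eqref{upper}, and for the others from Lemma \ref{tight}. As $7\beta/20<\beta/2$, all eight bounds hold together for some $x,y$. Finally $|x|+|g|+|y|-|xgy|=2(x^{-1}|gy)+2(g^{-1}|y)$, so it remains to increase $M$.
\end{proof}

\subsection{Bridges and betweenness.}
The following lemma does for bridges what \ref{proj}.2 does for geodesics.

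\begin{lem}\label{bridge}
Suppose that $D$ is bounded below. For every $j\in\Z$ there is a function $\ve_j(R)$, tending to $0$ as $R\to\infty$, with the following property. If $x-a^j-y\ (2\ka)$, then the bridge from $x$ to $y$ misses $B(e,R)$ with probability at most $\ve_j(R)\,e^{D(x^{-1}y)}$.
\end{lem}

\begin{proof}
Translating by $a^{-j}$ and changing $R$ by $|a^j|$, we may assume that $j=0$. We have $F(\cdot,\cdot)\le Ce^{-vd(\cdot,\cdot)}$ and $1/F(x,y)=e^{vd(x,y)}e^{D(x^{-1}y)}$. The bridge either visits a point $z$ with $|\tau(z)|\le\ka$, or makes a step from some $z$ to $zs$ with $\tau(z)<-\ka$ and $\tau(zs)>\ka$.

Let $|\tau(z)|\le\ka$. By \eqref{add}, $d(x,z)+d(z,y)\ge|x|+|y|+2|z|-C$. So $z$ is visited with probability at most $Ce^{-2v|z|}e^{D(x^{-1}y)}$.

Now let $\tau(z)<-\ka$ and $\tau(zs)>\ka$. By the triangle inequality, the step from $z$ to $zs$ is made with probability at most
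$$\frac{\Gr(x,z)\mu(s)\Gr(zs,y)}{\Gr(x,y)}\le C\mu(s)e^{v|s|}e^{D(x^{-1}y)}.$$
By \ref{proj}.2 the point $z^{-1}o$ is within $\ka/2$ of a fixed geodesic from $o$ to $so$. So for a given $s$ there are at most $C(1+|s|)$ such $z$, and they all satisfy $|z|\le|s|+\ka$.

Summing over $|z|>R$ in both cases, we can take
$$\ve_0(R)=C\sum_{|z|>R}e^{-2v|z|}+C\sum_{|s|>R-\ka}(1+|s|)e^{v|s|}\mu(s).$$
This tends to $0$ by \ref{ext}.2 and (M).
\end{proof}

\begin{cor}\label{split}
Suppose that $D$ is bounded below. If $x-a^j-y\ (2\ka)$ and $D(x^{-1}y)\le M$, then $D(x^{-1})$ and $D(y)$ are at most $C_{j,M}$.
\end{cor}

\begin{proof}
For some $R=R(j,M)$ the bridge meets $B(e,R)$ with probability at least $1/2$. Hence
$$F(x,y)\le2\sum_{|z|\le R}F(x,z)F(z,y)\le C_RF(x,e)F(e,y).$$
As $d(x,y)\le|x|+|y|$, this gives $D(x^{-1})+D(y)\le M+\log C_R$. Both summands are bounded below, so both are bounded above.
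\end{proof}

\subsection{Proof of Theorem A.}
If $D$ is bounded then $h=lv$ by \eqref{lln}. Conversely, let $h=lv$. Given $g$, take $x,y$ from Proposition \ref{plant}. By \eqref{subadd},
$$-M\le D(xgy)\le D(x)+D(g)+D(y)+vM\le D(g)+(2+v)M.$$
So $D$ is bounded below.

Multiplication by $b^{\pm1}$ on either side changes $D$ by a bounded amount. By \ref{red}.2 it is therefore enough to bound $D(g)$ above when $g$ is $T_0$-reduced. Put $k=T_0+2M+4\ka$ and apply Proposition \ref{plant} to $a^kga^k$. For the resulting $x,y$ put $x'=a^{-k}x^{-1}$ and $y'=a^ky$. Then
$$D(x'^{-1}gy')\le M,\qquad\tau(x')\le-T_0-M-4\ka,\qquad\tau(gy')\ge\tau(ga^k)-M\ge-T_0-M.$$
Corollary \ref{split} applied to $x'$ and $gy'$ gives $D(gy')\le C$. Next, $\tau(g^{-1})\le T_0$ and $\tau(y')\ge T_0+4\ka$. So the same corollary applied to $g^{-1}$ and $y'$ gives $D(g)\le C$. None of the constants depends on $g$. Theorem A is proved.\qed

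\subsection{A corollary of Theorem A}
The argument with midpoints below is taken from \cite{DG}.

\begin{cor}\label{cat}
Let $G$ act properly and cocompactly on a proper {\rm CAT(0)} space $X$, with a rank one isometry. If $G$ is not hyperbolic then $h<lv$ for every admissible measure satisfying {\rm(M)}.
\end{cor}

\begin{proof}
A rank one isometry is contracting \cite[Theorem 5.4]{BF}. Since $X$ is not hyperbolic, it contains an isometric copy of the Euclidean plane \cite[III.H.1.5]{BH}. Fix integers $m$ and $s$. Let $x,y,z_1,\dots,z_m\in G$ move $o$ boundedly close to the points $(-n,0),(n,0),(0,s),\dots,(0,ms)$ of this plane. For large $n$, all $d(x,z_i)$ and $d(z_i,y)$ equal $n$ up to an error independent of $m$ and $s$.

Suppose that $h=lv$. By Theorem A the bridge from $x$ to $y$ visits each $z_i$ with probability at least $c$. For $i\ne j$ it visits $z_i$ and later $z_j$ with probability $F(x,z_i)F(z_i,z_j)F(z_j,y)/F(x,y)\le Ce^{-vs}$. By inclusion-exclusion $1\ge mc-m^2Ce^{-vs}$. This is false if $m>2/c$ and $s$ is large.
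\end{proof}

\section{The Green function along tubes.}

\noindent{\bf Convention.} {\it Until the end of the proof of Theorem B, the space $X$ is a connected locally finite graph, $o$ is a vertex, the action is cocompact, and $h=lv$.}

\medskip
By Theorem A,
\begin{equation}\label{sim}
F(x,y)\asymp e^{-vd(x,y)}.
\end{equation}
So the factor $e^{D(x^{-1}y)}$ in Lemma \ref{bridge} is bounded. Also $u(xs)\le Ce^{v|s|}u(x)$ whenever $u$ is positive harmonic or $u=F(\cdot,y)$. By (M), the identity defining harmonicity therefore passes to pointwise limits of multiples of such functions.

The uniqueness argument in the next lemma goes back to Ancona \cite{An}.

\begin{lem}\label{martin}
{\sf1)} As $\tau(y)\to+\infty$, the function $F(\cdot,y)/F(e,y)$ converges pointwise to a positive harmonic function $K$.

{\sf2)} If $\tau(x)\le T$ then $K(x)\asymp_Te^{-v|x|}$. If $\tau(x)=k\ge\ka$ then $K(x)\ge c\,e^{v|a^k|-v|x|}$.

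{\sf3)} As $\tau(x)\to-\infty$ and $\tau(y)\to+\infty$, the ratio $Q(x,y)=\dfrac{F(x,y)}{F(x,e)F(e,y)}$ converges to a number $\theta\in[1,\infty)$.
\end{lem}

\begin{proof}
1) The value at $z$ lies between $F(z,e)$ and $1/F(e,z)$. So it suffices to show that any two subsequential limits $K,K'$ coincide. They are positive and harmonic, and $K(e)=K'(e)=1$. By \eqref{harn}, \eqref{add} and \eqref{sim},
\begin{equation}\label{anc}
F(z,a^m)K(a^m)\le K(z)\le CF(z,a^m)K(a^m)\qquad(m\ge\tau(z)),
\end{equation}
and the same holds for $K'$. Thus $K(z)\asymp F(z,a^m)/F(e,a^m)\asymp K'(z)$ for large $m$. So $K'/K$ is bounded away from $0$ and $\infty$.

Put $\lambda=\inf K'/K$ and $f=K'-\lambda K\ge0$. By \eqref{harn} and \eqref{anc}, $f(a^m)/K(a^m)\le Cf(z)/K(z)$ for $m\ge\tau(z)$. As $\inf f/K=0$, the ratio $K'(a^m)/K(a^m)$ tends to $\inf K'/K$. Exchanging $K$ and $K'$ shows that it also tends to $\sup K'/K$. Hence $K'=K$.

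2) The first estimate follows from \eqref{tail} and \eqref{sim} on taking $y=a^n$. For the second, \eqref{add} gives $d(x,a^k)\le|x|-|a^k|+\ka$, and \eqref{anc} with $z=e$ gives $K(a^k)\ge c$. Now use $K(x)\ge F(x,a^k)K(a^k)$.

3) Let $x-e-y\ (2\ka)$. Then $1\le Q(x,y)\le C$ by \eqref{add} and \eqref{sim}. Given $\ve>0$, Lemma \ref{bridge} and \eqref{entry} provide a ball $B$, independent of $x$ and $y$, such that
$$(1-\ve)Q(x,y)\le\sum_{z\in B}\frac{F_B(x,z)}{F(x,e)}\cdot\frac{F(z,y)}{F(e,y)}\le Q(x,y).$$
Since $B$ is finite, 1) shows that $Q(x,y)/Q(x,y')\to1$ as $\tau(y),\tau(y')\to+\infty$, uniformly in $x$. The same argument for $\check\mu$, $a^{-1}$ and $-\tau$ gives the corresponding statement in the first variable. So $Q$ satisfies the Cauchy criterion.
\end{proof}

Let $\|w\|=\lim|w^j|/j$ be the stable length of $w$. In hyperbolic groups stable lengths are rational with bounded denominators \cite{De}; see \cite{DG} for the relative case. We need this for tubes.

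\begin{lem}\label{rat}
There are integers $N$ and $k'$ such that $\|w\|\in\frac1N\Z$ whenever the powers of $w$ form a $k'$-tube.
\end{lem}

\begin{proof}
Take $k'$ from Lemma \ref{tube} for $k=\ka$, and increase it so that $\tau(w)\ge k'$ implies $|w|>3\ka$. Let $V$ be the finite set of vertices within $\ka$ of $o$. By \ref{tube} and \ref{proj}.2, a geodesic from $o$ to $w^jo$ meets $w^iV$ for every $0<i<j$. It meets these sets in order, because $|w^{i+1}|\ge|w^i|+|w|-\ka>|w^i|+2\ka$.

Consider the complete directed graph on $V$, with loops, and give the edge $(\xi,\xi')$ the integer weight $d_X(\xi,w\xi')$. By the above and the triangle inequality, $|w^j|$ is the least weight of a walk of $j$ steps from $o$ to $o$ in this graph. Such a walk splits into simple cycles, and any simple cycle can be entered and left in one step. So $\|w\|$ is the least mean weight of a simple cycle, and $N=(\#V)!$ works.
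\end{proof}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. If $p^{-1}q$ is reduced, put
$$\Theta(p,q)=\lim_{n\to\omega}\frac{F(pa^{-n},qa^n)}{F(a^{-n},a^n)}.$$
This is a normalization of the Na\"im kernel, which also appears in \cite{DG}. By \eqref{redadd} and \eqref{sim},
\begin{equation}\label{theta}
\Theta(p,q)\asymp_Te^{-vd(p,q)}\qquad\text{if $p^{-1}q$ is $T$-reduced.}
\end{equation}

\begin{prop}\label{lattice}
All values of $\Theta$ belong to the discrete subgroup $\Lambda=\exp(\frac vN\Z)$ of $\mathbb R_{>0}$.
\end{prop}

\begin{proof}
Let $g=p^{-1}q$ be $T$-reduced and put $w_n=a^nga^n$. The powers of $w_n$ form an $(n-T)$-tube. By Lemma \ref{tube}, as $n\to\infty$ we have $\tau(w_n^{-1})\to-\infty$ and $\tau(w_n^j)\to+\infty$ uniformly in $j\ge1$. So by \ref{martin}.3
$$F(e,w_n^{j+1})=F(w_n^{-1},w_n^j)=(\theta+o(1))\,F(e,w_n)F(e,w_n^j),$$
uniformly in $j$. By \eqref{sim}, $F(e,w_n^j)^{1/j}\to e^{-v\|w_n\|}$ as $j\to\infty$. Hence
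$$e^{-v\|w_n\|}=(\theta+o(1))\,F(e,w_n)=(\theta+o(1))\,F(pa^{-n},qa^n).$$
Dividing by the same formula for $p=q=e$ we get $\Theta(p,q)=\lim_\omega e^{v(\|a^{2n}\|-\|w_n\|)}$. This lies in $\Lambda$ by Lemma \ref{rat} and \eqref{theta}.
\end{proof}

\section{Cross-ratios of distant pairs.}

We call $(p,q)$ a {\it $T$-pair} if $\tau(p^{-1}q)\ge-T$ and $\tau(q^{-1}p)\le T$. If moreover $d(p,q)$ is large, then $p^{-1}q$ is $(T+\ka)$-reduced by \ref{red}.1, so $\Theta(p,q)$ is defined. Put
$$K_q(z)=K(q^{-1}z)=\lim_{n\to\infty}\frac{F(z,qa^n)}{F(e,a^n)}.$$
We will use the following consequence of \eqref{add}:
\begin{equation}\label{stab}
\text{if }|x|>d(x,y)+C_T,\text{ then}\quad
\begin{cases}\tau(x)\le T\ \Longrightarrow\ \tau(y)\le T+\ka,\\ \tau(x)\ge-T\ \Longrightarrow\ \tau(y)\ge-T-\ka.\end{cases}
\end{equation}

\begin{prop}\label{cross}
For every $T\ge\ka$ there is $R$ with the following property. Let $d(p,p')\le T$, $d(q,q')\le T$ and $d(p,q)\ge R$, and let $(p,q)$, $(p,q')$, $(p',q)$, $(p',q')$ be $T$-pairs. Then
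$$\frac{\Theta(p,q)}{\Theta(p,q')}=\frac{\Theta(p',q)}{\Theta(p',q')}.$$
\end{prop}

The plan is to send $q$ and $q'$ to infinity, which produces two harmonic functions with bounded ratio. Each quotient of values of $\Theta$ is an average of this ratio. If the ratio were not constant, these averages would approach its supremum without reaching it, and this cannot happen in $\Lambda$.

\begin{proof}
Suppose that there are counterexamples $(p_i,p'_i,q_i,q'_i)$ with $d(p_i,q_i)\to\infty$. After translating and passing to a subsequence, $p_i=e$ and $p'_i=p'$ is constant. In this proof constants may depend on $T$.

\smallskip
\noindent{\it Step 1. Limit functions.} Fix $z\in G$. By \eqref{stab}, for all large $i$,
\begin{equation}\label{behind}
\tau(q_i^{-1}z)\le T+\ka\qquad\text{and}\qquad\tau(q_i'^{-1}z)\le T+\ka.
\end{equation}
For such $i$, Lemma \ref{martin}.2 gives
\begin{equation}\label{KK}
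K_{q_i}(z)\asymp e^{-vd(z,q_i)}\asymp e^{-vd(z,q'_i)}\asymp K_{q'_i}(z),
\end{equation}
with constants independent of $z$. So
$$u=\lim_{i\to\omega}\frac{K_{q_i}}{K_{q'_i}(e)}\qquad\text{and}\qquad u'=\lim_{i\to\omega}\frac{K_{q'_i}}{K_{q'_i}(e)}$$
are positive harmonic functions with $u\asymp u'$ on the whole of $G$. Put $M=\sup u/u'$ and $f=Mu'-u$. The function $f$ is non-negative and harmonic, and $\inf f/u'=0$.

\smallskip
\noindent{\it Step 2. Facing points.} Call $p\in G$ {\it facing} if $\tau(p^{-1}q_i)\ge-T$ for $\omega$-almost all $i$. The points $e$ and $p'$ are facing. By \eqref{two}, for every $x\in G$ at least one of $x$ and $xb$ is facing.

Let $p$ be facing. By \eqref{stab} and \eqref{behind}, for $\omega$-almost all $i$ both $(p,q_i)$ and $(p,q'_i)$ are $(T+\ka)$-pairs. So for $\omega$-almost all $i$ the elements $p^{-1}q_i$ and $p^{-1}q'_i$ are $(T+2\ka)$-reduced. By \eqref{theta} and Proposition \ref{lattice}, the quotient $\Theta(p,q_i)/\Theta(p,q'_i)$ then lies in a finite subset of $\Lambda$. Hence it has the same value $\Phi(p)\in\Lambda$ for $\omega$-almost all $i$. Our assumption implies that $\Phi(e)\ne\Phi(p')$.

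\smallskip
\noindent{\it Step 3. $\Phi(p)$ is an average of $u/u'$.} Let $p$ be facing, let $i$ be as in Step 2, and let $0<\ve<1$. Apply Lemma \ref{bridge} with $j=-T-4\ka$ and translate by $p$. We obtain a radius $R_\ve$, independent of $p$ and $i$, such that for large $n$ the bridges from $pa^{-n}$ to $q_ia^n$ and to $q'_ia^n$ each meet $B=B(p,R_\ve)$ with probability at least $1-\ve$.

For $z\in B$ and a function $\varphi$ on $G$ put
$$m(z)=\lim_{n\to\omega}\frac{F_B(pa^{-n},z)}{F(pa^{-n},p)},\qquad m[\varphi]=\sum_{z\in B}m(z)\varphi(z).$$
Since $p\in B$, we have $\sum_zm(z)F(z,p)=1$. So the numbers $m(z)$ are finite and not all zero, and by \eqref{harn}
\begin{equation}\label{mf}
m[f]\ge f(p).
\end{equation}

By \eqref{entry}, the sum $\sum_{z\in B}F_B(pa^{-n},z)F(z,q_ia^n)$ lies between $(1-\ve)F(pa^{-n},q_ia^n)$ and $F(pa^{-n},q_ia^n)$. Divide by $F(a^{-n},e)F(e,a^n)$ and let $n\to\omega$. By Lemma \ref{martin},
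$$(1-\ve)\,\theta\,\Theta(p,q_i)\le m[K_{q_i}]\le\theta\,\Theta(p,q_i).$$
The same holds for $q'_i$. Moreover $\Theta(p,q'_i)\le CK_{q'_i}(p)$ by \eqref{theta} and \eqref{KK}. The weights $m(z)$ do not depend on $i$, so letting $i\to\omega$ we get
\begin{equation}\label{aver}
(1-\ve)\Phi(p)\le\frac{m[u]}{m[u']}\le\frac{\Phi(p)}{1-\ve},\qquad m[u']\le Cu'(p),
\end{equation}
where $C$ does not depend on $\ve$.

We have $m[u]/m[u']=M-m[f]/m[u']$. Using \eqref{mf} and \eqref{aver}, and then letting $\ve\to0$, we obtain
\begin{equation}\label{below}
\Phi(p)\le M-\frac{f(p)}{Cu'(p)}.
\end{equation}
From \eqref{aver} we also obtain, for every $\ve$,
\begin{equation}\label{above}
\Phi(p)\ge(1-\ve)\Bigl(M-\max_{B(p,R_\ve)}\frac f{u'}\Bigr).
\end{equation}

\smallskip
\noindent{\it Step 4. Maximum principle.} Choose $x_k$ with $f(x_k)/u'(x_k)\to0$, and a facing point $y_k\in\{x_k,x_kb\}$. By \eqref{harn} and \eqref{sim},
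$$\frac{f(z)}{u'(z)}\le Ce^{2vd(z,x_k)}\,\frac{f(x_k)}{u'(x_k)}.$$
So for each $\ve$ the maximum of $f/u'$ on $B(y_k,R_\ve)$ tends to $0$. By \eqref{below} and \eqref{above}, $\Phi(y_k)\to M$.

As $\Lambda$ is discrete and closed in $\mathbb R_{>0}$, we have $\Phi(y_k)=M$ for large $k$. Then $f(y_k)=0$ by \eqref{below}, and so $f\equiv0$ by \eqref{harn}. Now \eqref{below} and \eqref{above} give $\Phi(p)=M$ for every facing $p$. This contradicts $\Phi(e)\ne\Phi(p')$.
\end{proof}

\section{Strictness of the fundamental inequality.}

Choose $\rho$ such that every point of $X$ is within $\rho$ of the orbit $Go$. A {\it chain} is a sequence $x_0,\dots,x_k$ in $G$ with $d(x_{j-1},x_j)\le2\rho+1$. We begin with two lemmas on chains.

\begin{lem}\label{chain}
There is a constant $C_0$, and for every $T$ there is $R$, with the following property. Let $d(q,q')\le T$. Let $x_0,\dots,x_k$ be a chain outside $B(q,R)$ such that $\tau(q^{-1}x_j)\le T$ and $\tau(q'^{-1}x_j)\le T$ for all $j$. Then the values of $K_q/K_{q'}$ at $x_0$ and at $x_k$ differ by a factor of at most $C_0$.
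\end{lem}

The point of the lemma is that $C_0$ does not depend on $T$.

\begin{proof}
By \eqref{two}, choose $p_j\in\{x_j,x_jb\}$ with $\tau(p_j^{-1}q)\ge-\ka$. If $R$ is large then $\tau(p_j^{-1}q')\ge-2\ka$ by \eqref{stab}. By \ref{proj}.1 the numbers $\tau(q^{-1}p_j)$ and $\tau(q'^{-1}p_j)$ are at most $T+\ka|b|+\ka$. The distances $d(p_{j-1},p_j)$ are bounded. So for large $R$, Proposition \ref{cross} shows that $\Theta(p_j,q)/\Theta(p_j,q')$ does not depend on $j$.

For large $R$, Lemma \ref{red}.1 gives $\tau(p_j^{-1}qa^n)\ge-3\ka$ for all $n\ge0$. By \eqref{tail} and \eqref{sim},
$$F(p_ja^{-n},qa^n)\asymp e^{-v|a^n|}F(p_j,qa^n),\qquad F(a^{-n},a^n)\asymp e^{-v|a^n|}F(e,a^n).$$
Hence $\Theta(p_j,q)\asymp K_q(p_j)\asymp K_q(x_j)$, with constants independent of $T$. The same holds for $q'$, and the lemma follows.
\end{proof}

\begin{lem}\label{end}
There are $T_1$ and $R_1$ such that every chain outside $B(e,R_1)$ with $\tau(x_0)\le\ka$ satisfies $\tau(x_j)\le T_1$ for all $j$.
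\end{lem}

\begin{proof}
By \ref{proj}.1 there is an integer $\ka_1$ bounding the change of $\tau$ in one step of a chain. Let $T_1>\ka+\ka_1$, and suppose that $\tau$ exceeds $T_1$ on the chain. Let $y$ be the first point where it does. Let $x$ be the successor of the last point before $y$ at which $\tau\le\ka$. Then $\tau(x)\le\ka+\ka_1$, and $\ka<\tau\le T_1+\ka_1$ on the subchain from $x$ to $y$. By \eqref{two}, $\tau(b^{-1}z)\le\ka$ for every point $z$ of this subchain.

Lemma \ref{martin}.2 now gives
$$\frac{K_e(x)}{K_b(x)}\le C,\qquad\frac{K_e(y)}{K_b(y)}\ge c\,e^{v|a^{\tau(y)}|},$$
where $c$ and $C$ do not depend on $T_1$. Fix $T_1$ such that $c\,e^{v|a^n|}>C_0C$ for all $n>T_1$. For large $R_1$ this contradicts Lemma \ref{chain} with $q=e$ and $q'=b$.
\end{proof}

\medskip
\noindent{\it Proof of Theorem B.} A virtually cyclic group is virtually free. Since $v<\infty$ for a cocompact action, we may therefore assume that the Conventions of Sections 2 and 5 hold.

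\smallskip
\noindent{\bf Claim.} {\it There is $R$ such that, whenever $\zeta$ lies on a geodesic between $\xi,\xi'\in X$, every path from $\xi$ to $\xi'$ comes within $R$ of $\zeta$.}

\smallskip
We will first choose a number $L$ and then $R>L$. Suppose that some path from $\xi$ to $\xi'$ stays at distance more than $R$ from $\zeta$. Let $\zeta'$ be the point of the geodesic at distance $L$ from $\zeta$ in the direction of $\xi'$. Take a chain $x_0,\dots,x_k$ such that all $x_jo$ are within $\rho$ of the path, and $x_0o$ and $x_ko$ are within $\rho$ of $\xi$ and $\xi'$ respectively.

By \eqref{two} there are $q,q'\in G$ such that $qo$ and $q'o$ are within $\rho+|b|$ of $\zeta$ and $\zeta'$ respectively, and
$$\tau(q^{-1}x_0)\le\ka,\qquad\tau(q'^{-1}x_0)\le\ka.$$
If $R$ is large, Lemma \ref{end} gives $\tau(q^{-1}x_j)\le T_1$ and $\tau(q'^{-1}x_j)\le T_1$ for all $j$. By \ref{martin}.2,
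$$\frac{K_q(x_j)}{K_{q'}(x_j)}\asymp e^{v(d(x_j,q')-d(x_j,q))},$$
with constants independent of $L$. So this ratio is at least $c\,e^{vL}$ for $j=0$ and at most $Ce^{-vL}$ for $j=k$. Fix $L$ with $c\,e^{vL}>C_0Ce^{-vL}$. For large $R$ we obtain a contradiction with Lemma \ref{chain}, applied with $T\ge\max(T_1,L+2\rho+2|b|)$. The Claim is proved.

\smallskip
By Manning's criterion \cite[Theorem 4.6]{Ma}, a geodesic space in which the Claim holds for midpoints $\zeta$ is quasi-isometric to a simplicial tree. The group $G$ is finitely generated and quasi-isometric to $X$. A finitely generated group quasi-isometric to a tree is virtually free, by the theorems of Stallings and Dunwoody (see \cite[Chapter 20]{DK}). Theorem B is proved.\qed

\begin{cor}\label{relhyp}
Let $G$ be a finitely generated group which is non-elementary relatively hyperbolic or has non-trivial Floyd boundary. If $G$ is not virtually free, then $h<lv$ for every word metric and every admissible measure satisfying {\rm(M)}.
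\end{cor}

\begin{proof}
Such a group has a contracting element for its action on the Cayley graph of any finite generating set \cite{GP2}, \cite[\S7]{Y1}. So Theorem B applies.
\end{proof}

\noindent{\bf Remark.} The same proof works for the standard Cayley graphs of right-angled Artin groups which are not direct products (see \cite{Y2}), and of finitely generated infinite graphical $Gr'(1/6)$ groups defined by graphs with finite components \cite{ACGH}. These graphs have contracting elements, so $h<lv$ unless the group is virtually free.

\medskip
We end with a consequence for the Floyd metric with scaling function $\lambda^n$, and for the shortcut metric which it induces on the Bowditch boundary (see \cite[\S4]{GP1}).

\begin{cor}\label{dim}
Let $G$ be a finitely generated non-elementary relatively hyperbolic group which is not virtually free. Fix a word metric and an admissible measure satisfying {\rm(M)}. Then for all $\lambda<1$ close enough to $1$, the harmonic measure on the Floyd boundary has strictly smaller Hausdorff dimension than this boundary. The same holds on the Bowditch boundary.
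\end{cor}

\begin{proof}
For such $\lambda$ both boundaries have dimension $v/|\log\lambda|$ \cite{PY}, and both harmonic measures have dimension $h/(l\,|\log\lambda|)$ \cite{DY}. Apply Corollary \ref{relhyp}.
\end{proof}

\end{document}
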